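\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newenvironment{proof}{\noindent {\bf Proof}}{\hfill $\square$ \vspace{0.4cm}}
\newcommand{\vip}{\vskip0.15cm}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cS}{{\cal S}}
\newcommand{\indiq}{{\bf 1}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\rad}{{\rm rad}}

\newtheorem{theo}{\indent Theorem}[section]
\newtheorem{prop}[theo]{\indent Proposition}
\newtheorem{lem}[theo]{\indent Lemma}
\newtheorem{defin}[theo]{\indent Definition}
\newtheorem{nota}[theo]{\indent Notation}
\numberwithin{equation}{section}

\begin{document}

\title{On the size of clusters in the multi-dimensional forest-fire process}
\author{Claude}
\date{Autonomous unpublished manuscript}
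\maketitle

\begin{abstract}
\noindent We study the Drossel--Schwabl forest-fire process in dimension $d\geq 2$: trees grow at rate $1$, and each tree is ignited at rate $\la$, which destroys its whole cluster. We prove that for every $\la>0$ the size of a cluster has an exponential tail, uniformly in the volume, the initial condition and the time $t\geq 1$, and that the cutoff of this tail is at most a power of $1/\la$. At equilibrium the cutoff is also at least a power of $1/\la$, cluster sizes satisfy a power-law lower bound, and in any limit $\la\to0$ they have an infinite moment of some order less than $1$. The main tool is a two-arm estimate which does not deteriorate as $\la\to0$.
\end{abstract}

\section{Notations and main results}\label{intro}

Fix $d\geq2$, put $D=2d$, and let $\tor_N=(\zz/N\zz)^d$ for $N\geq3$. We call {\it domain} any subset $V$ of some $\tor_N$, with its nearest-neighbour edges. This covers the tori and all finite subsets of $\zz^d$. Unless otherwise stated, distances refer to the $\ell^\infty$ distance of the torus.

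On each site of $V$, {\it seeds} fall at rate $1$ and {\it matches} fall at rate $\la>0$, according to independent Poisson processes. Seeds and matches are both called {\it marks}. A seed makes its site occupied. A match falling on an occupied site {\it burns} the connected component of occupied sites containing it: all these sites become vacant at once. A match falling on a vacant site has no effect. We write $\eta_t\subset V$ for the set of sites occupied at time $t$, and call $(\eta_t)_{t\geq0}$ the $\la$-forest-fire process on $V$.

For a configuration $\eta$, we denote by $\cC(\eta,x)$ the {\it cluster} of $x$, that is, the connected component of $\eta$ containing $x$, and by $\rad(\eta,x)$ the largest distance from $x$ to a site of this cluster. If $x\notin\eta$, then $\cC(\eta,x)=\emptyset$ and $\rad(\eta,x)=0$.

Throughout the paper, an arbitrary number $\la_0\geq1$ is fixed and $\la\in(0,\la_0]$. {\it All constants depend only on $d$ and $\la_0$.} Here is our main result.

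\begin{theo}\label{main}
There are constants $C,c>0$ such that for every $\la\in(0,\la_0]$, every domain $V$, every initial condition, all $t\geq1$, $x\in V$ and $n\geq1$,
\begin{equation}\label{tails}
P[\rad(\eta_t,x)\geq n]\leq Ce^{-c\la^{8d}n},\qquad
P[|\cC(\eta_t,x)|\geq n]\leq Ce^{-c\la^{8d^2}n}.
\end{equation}
\end{theo}

We turn to the equilibrium. On $\tor_N$ the process is an irreducible finite Markov chain. Let $\Pi_{\la,N}$ be its invariant distribution, seen as the law of a periodic subset of $\zz^d$, and let $\cI_\la$ be the set of weak limit points of $\Pi_{\la,N}$ as $N\to\infty$. This set is not empty, and its elements are translation invariant. We abbreviate $\cC=\cC(\eta,0)$.

\begin{theo}\label{equi}
There is a constant $c>0$ such that (a), (b) and (c) hold for all $\la\in(0,\la_0]$ and all $\Pi\in\cI_\la$.

(a) The bounds (\ref{tails}) hold under $\Pi$. The process on $\zz^d$ with initial law $\Pi$ can be obtained by a graphical construction, and it is stationary.

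(b) We have $c\la^{-d/(d+1)}\leq E_\Pi[|\cC|]\leq\la^{-1}$.

(c) We have $\Pi[|\cC|\geq n]\geq c\,n^{-1-1/d}$ for $1\leq n\leq c\la^{-d/(d+1)}$.

(d) If $\Pi_0$ is a weak limit of a sequence $\Pi_k\in\cI_{\la_k}$ with $\la_k\to0$, then
\begin{equation}
E_{\Pi_0}[|\cC|^\alpha]=\infty\quad\hbox{for every}\quad\alpha>1-\frac1{4d-1}.
\end{equation}
\end{theo}

To see what these statements mean together, define the {\it cutoff size} of $\Pi\in\cI_\la$ by $n_*=\inf\{u>0;\;E_\Pi[e^{|\cC|/u}]\leq2\}$. Points (a) and (b) and Jensen's inequality give
\begin{equation}\label{cutoff}
c\la^{-d/(d+1)}\leq n_*\leq C\la^{-8d^2}.
\end{equation}
So in every dimension the forest has a finite characteristic size for each $\la>0$, this size diverges at a polynomial rate as $\la\to0$, and heavy tails appear in the limit. Such a polynomially diverging cutoff is the basic assumption of the scaling theories of this model. Points (b) and (c) are elementary. The real work lies in Theorem \ref{main} and in point (d).

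Several questions are left open. Our exponents are certainly not optimal: mean-field heuristics suggest $\la^{-2}$ as an upper bound in (\ref{cutoff}), and $1/2$ as the threshold in (d). We do not exclude that $\Pi_0$ has infinite clusters. Nor do we prove that the invariant distribution is unique.

\vip

The model is due to Henley \cite{henley} and Drossel--Schwabl \cite{ds}. It is one of the standard examples of self-organized criticality in the sense of Bak--Tang--Wiesenfeld \cite{btw}. Its cluster size distribution for small $\la$ has been simulated extensively, and its precise scaling form is debated, see Grassberger \cite{grass}.

In dimension one, much is known. For $\la=1$, Bressaud and Fournier \cite{bf1}, whose paper is our starting point, proved uniqueness and exponential mixing of the invariant distribution. For small $\la$, van den Berg--J\'arai \cite{vdbj}, Brouwer--Pennanen \cite{bp} and Bressaud--Fournier \cite{bf2} described the density of vacant sites and the sizes of clusters, the relevant scale being $1/(\la\log(1/\la))$. On the complete graph, R\'ath and T\'oth \cite{rt} established self-organized criticality for a bond version of the process.

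For $d\geq2$, D\"urre constructed the infinite-volume process \cite{du1} and proved its uniqueness, first for large $\la$ \cite{du2}, then for all $\la$ under a condition on the initial clusters \cite{du3}. The result closest to Theorem \ref{main} is \cite[Theorem 2]{du3}, recalled in \cite{stahl}: under that condition, cluster sizes are tight uniformly in time. Stahl \cite{stahl} used it to show that limits of the invariant distributions on tori are invariant, so that the last assertion of Theorem \ref{equi}-(a) is hers. In the plane, fires close to the critical time of percolation have been analysed, for this model and for variants, in \cite{vdbb2,kms,vdbn1,vdbn2}. These works do not concern large times.

The comparison with a Bernoulli process used in \cite{bf1} bounds the forest, at equilibrium, by site percolation with density $1/(1+\la)$. This yields an exponential tail when that density is subcritical. It says nothing for small $\la$, nor for $\la=1$ when $d\geq3$, see \cite{cr}. We know of no earlier exponential bound in these cases.

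\vip

A cluster of size $n$ burns at rate $\la n$, so that Theorem \ref{main} may look natural. The difficulty is that when $d\geq2$, it may also double its size at a rate of order $n$. For this it suffices that a positive proportion of its boundary touches other large clusters. We thus have to prove that such {\it contacts} are scarce.

For Bernoulli percolation, this is the two-arm estimate of Aizenman--Kesten--Newman \cite{akn}, see also \cite{ggr,cerf,hutch}, from which we borrow the idea of Lemma \ref{akn}. Given the history of fires, the forest is an inhomogeneous Bernoulli percolation. But the estimate of \cite{akn} breaks down at sites which have just been touched by a fire, since these are known to be vacant. Our key remark is that during a short period, a typical contact can be touched by at most $2d-2$ fires. Hence among $2d-1$ well-separated time scales, there is one at which the estimate does apply to it.

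\vip

Section \ref{history} contains the conditional independence property, and Section \ref{contacts} the bound on contacts. In Section \ref{burn}, we show that when contacts are scarce, fires win against growth in a box of polynomial size. Theorem \ref{main} follows in Section \ref{concl} by a block argument. Theorem \ref{equi} is proved in Section \ref{equil}.

\section{The history of fires}\label{history}

Until the end of Section \ref{concl}, a domain $V$ and a deterministic initial condition are fixed, and $\cF_t$ is the $\sigma$-field generated by the marks up to time $t$. For $K\subset V$, we write $\partial K$ for the set of sites of $V\setminus K$ adjacent to $K$. A site is {\it sown} during a time interval if it receives a seed during this interval.

\begin{defin}
Consider a match falling on $y$, and let $F$ be the set it burns, possibly empty. We say that this match {\rm inspects} the sites of $\{y\}\cup F\cup\partial F$. We denote by $\cH_s$ the $\sigma$-field generated by the times and positions of the matches up to time $s$, and by the sets they burn.
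\end{defin}

An inspected site is vacant just after the inspection. The history $\cH_s$ tells us nothing about the seeds falling on a site after its last inspection, whence the following lemma.

\begin{lem}\label{indep}
Let $0<\Delta\leq s$. Conditionally on $\cH_s$, the variables $\indiq_{\{x\in\eta_s\}}$, $x\in V$, are independent, and $P[x\notin\eta_s\,|\,\cH_s]\leq e^{-\Delta}$ for every site $x$ which is not inspected during $(s-\Delta,s]$.
\end{lem}

\begin{proof}{\bf .}
Condition on the matches $(u_1,y_1),\dots,(u_k,y_k)$, where $u_1<\dots<u_k\leq s$. Fix sets $F_1,\dots,F_k$, each $F_i$ being either empty, or connected and containing $y_i$. Put $I_i=\{y_i\}\cup F_i\cup\partial F_i$. The $i$-th match burns exactly $F_i$ if and only if $\eta_{u_i-}\cap I_i=F_i$. In this case it leaves $I_i$ vacant and changes nothing outside $I_i$.

By induction on $i$, the event that the burnt sets are $F_1,\dots,F_k$ is therefore $\bigcap_{x\in V}G_x$, where $G_x$ is the following event. For each $i$ such that $x\in I_i$, the site $x$ belongs to $F_i$ if and only if it is sown during $(u_{i'},u_i)$, where $i'$ is the last index before $i$ with $x\in I_{i'}$. When there is no such $i'$, the latter condition is replaced by: $x\in\eta_0$ or $x$ is sown before $u_i$.

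Let $\pi(x)$ be the last $u_i$ such that $x\in I_i$, or $0$ if there is none. Then $G_x$ depends only on the seeds falling on $x$ before $\pi(x)$. So given $\bigcap_xG_x$, the seeds falling on $x$ after $\pi(x)$, for $x\in V$, still form independent Poisson processes with rate $1$. Finally, $x\in\eta_s$ if and only if $x$ is sown during $(\pi(x),s]$, or $x\in\eta_0$ and $x$ is never inspected.
\end{proof}

\section{Contacts between clusters}\label{contacts}

We work with clusters restricted to a set $B\subset V$, so that all our events are local.

\begin{nota}\label{par}
(i) A {\rm piece} of $\eta$ in $B$ is a connected component of $\eta\cap B$. For a family $\cK$ of pieces in $B$, we denote by $\Gamma(\cK)$ the set of its {\rm contacts}, that is, of the sites of $B$ adjacent to at least two members of $\cK$. Contacts are necessarily vacant.

(ii) For $K\subset V$, $\widehat K$ is the set of sites at graph distance at most $2$ from $K$. Thus $|\widehat K|\leq(D^2+1)|K|$.

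(iii) For an integer $m\geq m_0$, we set
\begin{equation}
\tau=(\log m)^2,\qquad p=e^{-\tau/2},\qquad\varphi=\Big(\frac{\tau^{2d}}m\Big)^{1/(4d-1)},
\end{equation}
and we call $\cB$ the collection of the sets $B\subset V$ with $|B|\leq m^{2d}$.

(iv) A family of events $(E(B))_{B\in\cB}$ is {\rm rare} if $P[E(B_1)\cap\dots\cap E(B_k)]\leq p^k$ whenever $\widehat B_1,\dots,\widehat B_k$ are pairwise disjoint.
\end{nota}

The constant $m_0$ will be increased finitely many times. For now, we take it so large that $\tau\geq1$, $\varphi\leq1/2$ and $4m^{4d}e^{-\tau}\leq p$ for all $m\geq m_0$.

The next proposition is the heart of the paper. Observe that it is uniform in $\la\in(0,\la_0]$.

\begin{prop}\label{sparse}
There is a constant $A$ with the following property. Say that a configuration is {\rm sparse} in $B$ if every family $\cK$ of its pieces in $B$ satisfies
\begin{equation}\label{dfsparse}
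|\Gamma(\cK)|\leq A\varphi\sum_{K\in\cK}\max(|K|,m).
\end{equation}
For all $m\geq m_0$ and $s\geq1/2$, there are rare families $E_1,\dots,E_{4d-1}$ such that for each $B\in\cB$, $\eta_s$ is sparse in $B$ outside $E_1(B)\cup\dots\cup E_{4d-1}(B)$.
\end{prop}

We need two lemmas. The first one is a form of the argument of \cite{akn} which holds simultaneously for all families of pieces.

\begin{lem}\label{akn}
Let $B\in\cB$, $O\subset B$ and $\Delta\in(0,1]$. Let $\omega$ be a random subset of $B$ in which the sites are independently vacant with probabilities $q_x$, where $q_x\leq e^{-\Delta}$ for $x\in O$. With probability at least $1-p$, every family $\cK$ of pieces of $\omega$ satisfies
\begin{equation}\label{eqakn}
|\Gamma(\cK)\cap O|\leq2(D+1)\varphi\sum_{K\in\cK}|K|+\frac{2\tau|\cK|}{\varphi\Delta}.
\end{equation}
\end{lem}

\begin{proof}{\bf .}
For $x\in O$, put $\xi_x=1$ if $x\notin\omega$ and $\xi_x=-q_x/(1-q_x)$ if $x\in\omega$. For $x\notin O$, put $\xi_x=0$. For $x\in O$ we have $q_x/(1-q_x)\leq1/\Delta$. Hence in all cases $E[\xi_x]=0$, $|\xi_x|\leq1/\Delta$ and $E[\xi_x^2]\leq1/\Delta$. Since $e^u\leq1+u+u^2$ for $|u|\leq1$,
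\begin{equation}\label{mgf}
E[e^{\pm\varphi\Delta\xi_x}]\leq e^{\varphi^2\Delta}.
\end{equation}

For a non-empty set $R\subset B$, let $W(R)$ be the union of $R$, of the pieces meeting $R$, and of the sites of $B$ adjacent to these pieces. Put $h(R)=\sum_{x\in W(R)}\xi_x$. We can discover $W(R)$ one site at a time: we reveal the sites of $R$, and then, as long as possible, a new site of $B$ adjacent to a revealed occupied site. Each site is chosen in view of the previous ones only, so that (\ref{mgf}) and optional stopping give
$$
E\big[\exp\big(\pm\varphi\Delta h(R)-\varphi^2\Delta|W(R)|\big)\big]\leq1.
$$
We apply Markov's inequality and sum over $R$. Outside an event of probability at most $2\sum_{k\geq1}|B|^ke^{-k\tau}\leq4|B|e^{-\tau}\leq p$, we have
\begin{equation}\label{hbound}
|h(R)|\leq\varphi|W(R)|+\frac{\tau|R|}{\varphi\Delta}\quad\hbox{for all }R.
\end{equation}

Now take a non-empty family $\cK$, and let $R$ consist of one site from each of its members. Then $W(R)=\bigcup_{x\in R}W(\{x\})$. The sites lying in several of the sets $W(\{x\})$ are exactly the contacts of $\cK$. They are vacant, so that
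$$
|\Gamma(\cK)\cap O|\leq\sum_{x\in R}h(\{x\})-h(R).
$$
We conclude by (\ref{hbound}), since $|W(R)|\leq\sum_{x\in R}|W(\{x\})|\leq(D+1)\sum_{K\in\cK}|K|$.
\end{proof}

The second lemma says that few marks fall near a cluster during a short period. The cluster itself depends on these marks, in a complicated way because of fires. We therefore consider all the shapes it could take.

\begin{lem}\label{marks}
There is a constant $A_1$ such that the following holds. Let $B\in\cB$, let $\omega\subset V$ be deterministic, and let $I$ be a time interval of length $\delta$. Call a non-empty connected set $K\subset B$ {\rm compatible} if there is $U\subset K$ such that all the sites of $U$ are sown during $I$ and $K\setminus U$ is a union of pieces of $\omega$ in $B$. Let $X(K)$ be the number of marks falling on $\widehat K$ during $I$. With probability at least $1-p$, every compatible set $K$ satisfies
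\begin{equation}\label{eqmarks}
X(K)\leq A_1\delta|K|+\tau.
\end{equation}
\end{lem}

\begin{proof}{\bf .}
{\bf Step 1.} Fix $x\in B$, $n\geq1$ and $j\geq0$. Consider the pairs $(K,U)$ such that $x\in K\subset B$, $K$ is connected, $|K|=n$, $U\subset K$, $|U|=j$, and $K\setminus U$ is a union of pieces of $\omega$ in $B$. We claim that there are at most $\binom{Dn+1}{j}2^{Dj+1}$ of them.

Build a list of sites, starting from $x$, and read it in order. Whenever the current site lies in $K$, append its neighbours in $B$ which are not yet listed, in a fixed order. The final list has length at most $Dn+1$. Label each entry according to whether it lies in $U$, in $K\setminus U$, or outside $K$. The sequence of labels determines $(K,U)$.

There are at most $\binom{Dn+1}j$ choices for the positions carrying the label $U$. Consider another entry, which was appended by a site of $K\setminus U$. It lies in $K\setminus U$ if and only if it lies in $\omega$, so its label is forced. The remaining entries are $x$ and those appended by a site of $U$. There are at most $Dj+1$ of them, with two possible labels each. This proves the claim.

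\vip

{\bf Step 2.} A Poisson variable $S$ with mean $\delta$ satisfies $E[\indiq_{\{S\geq1\}}e^S]\leq E[Se^S]=e\delta E[e^S]$. Thus, for each pair as above,
$$
E\big[\indiq_{\{U\hbox{\scriptsize\ is sown}\}}e^{X(K)}\big]\leq(e\delta)^j\exp\big((e-1)(1+\la_0)(D^2+1)\delta n\big).
$$
Moreover,
$$
\sum_j\binom{Dn+1}j2^{Dj+1}(e\delta)^j=2(1+2^De\delta)^{Dn+1}\leq2\exp\big(2^De(D+1)\delta n\big).
$$
Put $A_1=(e-1)(1+\la_0)(D^2+1)+2^De(D+1)$. By Markov's inequality, (\ref{eqmarks}) fails for some compatible set of size $n$ containing $x$ with probability at most $2e^{-\tau}$. Summing over $x$ and $n\leq|B|$ gives $2|B|^2e^{-\tau}\leq p$.
\end{proof}

\begin{proof} {\bf of Proposition \ref{sparse}.}
{\bf Step 1.} We first introduce the time scales. Put $J=D-1$ and $\rho=\tau/\varphi^2\geq2$. For $j=0,\dots,J$, set
$$
\delta_j=\varphi\rho^{j-J},\qquad s_j=s-\delta_j.
$$
The definition of $\varphi$ is made in such a way that
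\begin{equation}\label{scales}
\tau/m=\delta_0<\delta_1<\dots<\delta_J=\varphi.
\end{equation}
In particular $s_J\geq0$. For $j\leq J-1$, the {\it window} $(s_{j+1},s_j]$ has a length $\Delta_j\leq1$ which satisfies
\begin{equation}\label{window}
\Delta_j\geq\frac{\rho\delta_j}2=\frac{\tau\delta_j}{2\varphi^2}.
\end{equation}
Let $O_j$ be the set of sites which are not inspected during this window.

\vip

{\bf Step 2.} We define the exceptional events.

For $j=0,\dots,J-1$, consider the event that (\ref{eqakn}) fails for some family, with $\omega=\eta_{s_j}\cap B$, $O=O_j\cap B$ and $\Delta=\Delta_j$. The set $O_j$ is $\cH_{s_j}$-measurable. By Lemmas \ref{indep} and \ref{akn}, conditionally on $\cH_{s_j}$, these events have probability at most $p$ and are independent for disjoint sets $B$. So they form a rare family.

For $j=0,\dots,J$, consider the event that (\ref{eqmarks}) fails for some compatible set, with $\omega=\eta_{s_j}$ and $I=(s_j,s]$. Conditionally on $\cF_{s_j}$, it has probability at most $p$ and depends only on the marks in $\widehat B\times I$. So we get a rare family again.

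This makes $2J+1=4d-1$ families. From now on we fix $B$ and assume that none of the corresponding events occurs. We also fix a family $\cK$ of pieces of $\eta_s$ in $B$, and put $\Sigma=\sum_{K\in\cK}\max(|K|,m)$.

\vip

{\bf Step 3.} We follow $\cK$ backwards in time. If a site $y\in B$ is occupied throughout $[s_j,s]$, then so is its whole piece of $\eta_{s_j}$, because the first fire reaching this piece would burn $y$. This piece is then contained in the piece of $y$ at time $s$. Let $\cK_j$ be the family of those pieces of $\eta_{s_j}$ in $B$ which stay occupied during $[s_j,s]$ and are contained in a member of $\cK$.

Take $K\in\cK$, and let $U$ be the set of sites of $K$ which are in no member of $\cK_j$. These sites are not occupied throughout $[s_j,s]$, so they are sown during $(s_j,s]$. Hence $K$ is compatible. By (\ref{eqmarks}) and (\ref{scales}), the number $X_j(K)$ of marks in $\widehat K\times(s_j,s]$ satisfies
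\begin{equation}\label{xj}
X_j(K)\leq(A_1+1)\delta_j\max(|K|,m).
\end{equation}
Since $K$ is connected, either it is itself a member of $\cK_j$, or each member of $\cK_j$ inside $K$ is adjacent to $U$. So $K$ contains at most $1+DX_j(K)$ members of $\cK_j$. As $\delta_jm\geq1$, we obtain, with $A_2=1+D(A_1+1)$,
\begin{equation}\label{kj}
|\cK_j|\leq A_2\delta_j\Sigma,\qquad\sum_{K\in\cK_j}|K|\leq\Sigma.
\end{equation}
Inserting (\ref{kj}) and (\ref{window}) in (\ref{eqakn}), we find for $j\leq J-1$
\begin{equation}\label{typej}
|\Gamma(\cK_j)\cap O_j|\leq\big(2(D+1)+4A_2\big)\varphi\Sigma.
\end{equation}

{\bf Step 4.} Call a contact $z\in\Gamma(\cK)$ {\it quiet} if no mark falls on $z$ or on its neighbours during $(s_J,s]$. A mark which prevents a contact from being quiet lies in $\widehat K$ for some $K\in\cK$, and it affects at most $D+1$ contacts. By (\ref{xj}) with $j=J$, at most $(D+1)(A_1+1)\varphi\Sigma$ contacts are not quiet.

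\vip

{\bf Step 5.} We now show that every quiet contact $z$ belongs to $\Gamma(\cK_j)\cap O_j$ for some $j\leq J-1$.

Let $y$ and $y'$ be neighbours of $z$ lying in two different members of $\cK$. They are not sown during $(s_J,s]$, so they are occupied throughout $[s_J,s]$. For each $j$, they thus lie in two different members of $\cK_j$, and $z\in\Gamma(\cK_j)$.

Next, $z$ is not burnt during $(s_J,s]$, since $y$ would burn with it, and $z$ receives no match. Hence each match which inspects $z$ during this period burns a neighbour of $z$ other than $y$ and $y'$. There are at most $D-2$ such neighbours, and each of them burns at most once, because it is not sown. So $z$ is inspected at most $D-2=J-1$ times. Since there are $J$ disjoint windows, $z\in O_j$ for some $j$.

Together with Step 4 and (\ref{typej}), this gives (\ref{dfsparse}) with
$A=(D+1)(A_1+1)+J(2(D+1)+4A_2)$.
\end{proof}

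\section{Burning the large clusters}\label{burn}

We now let the scale $m$ depend on $\la$. We choose a period $\delta$ which is long enough for all pieces larger than $m$ to burn, but too short for the other pieces to percolate. This is a quantitative form of self-destructive percolation \cite{vdbb1}. We set
\begin{equation}\label{choice}
m=\max\big(m_0,\lceil\la^{-(8d-1)}\rceil\big),\quad\delta=\frac\tau{\la m},\quad r=\lceil\tau\rceil,\quad L=(2r+1)m.
\end{equation}
Then $1/\la\leq m^{1/(8d-1)}$, whereas $\sqrt\varphi$ equals $m^{-1/(8d-2)}$ times a power of $\log m$. So the three quantities
$$
\delta,\qquad\delta m\sqrt\varphi=\frac{\tau\sqrt\varphi}\la,\qquad\delta^2m=\frac{\tau^2}{\la^2m}
$$
are arbitrarily small, uniformly in $\la$, if $m_0$ is large enough. We may thus assume that
\begin{equation}\label{small}
2D\delta\leq\frac12,\quad4D^2\delta m\sqrt{A\varphi}+8D^3\delta^2m\leq\frac1e,\quad2^{-m}\leq e^{-\tau},\quad(4L)^d\leq m^{2d}.
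\end{equation}
In view of the graphical construction of Section \ref{equil}, we study a configuration slightly larger than $\eta_t$, namely
\begin{equation}
\eta_t^+=\eta_t\cup\{x\in V;\;x\hbox{ is sown during }(t,t+\delta]\}.
\end{equation}

\begin{prop}\label{local}
Let $t\geq1$ and $s=t-\delta$. There is a rare family $E_{4d}$ such that for each $B\in\cB$, if $\eta_s$ is sparse in $B$ and $E_{4d}(B)$ does not occur, then all the pieces of $\eta_t^+$ in $B$ have a diameter less than $L$.
\end{prop}

\begin{proof}{\bf .}
We condition on $\cF_s$ and assume that $\eta_s$ is sparse in $B$. A piece of $\eta_s$ in $B$ is {\it small} if it has at most $m$ sites, and {\it large} otherwise. Let $\cS$ be the family of small pieces, and let $Z$ be the set of sites of $B$ lying in no small piece. In this proof, {\it sown} means sown during $(s,t+\delta]$, which has probability at most $2\delta$. We write $\|\cdot\|$ for the operator norm on $\ell^2(\cS)$.

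\vip

{\bf Step 1.} For distinct $K,K'\in\cS$, let $b(K,K')$ be the number of sites of $B$ adjacent to both, and put $b(K,K)=0$. We claim that
\begin{equation}\label{normb}
\|b\|\leq2D^2m\sqrt{A\varphi}.
\end{equation}
We use a classical orientation argument, found for instance in Hayes \cite{hayes}. For any $\cK\subset\cS$, (\ref{dfsparse}) gives
$$
\sum_{K,K'\in\cK}b(K,K')\leq D^2|\Gamma(\cK)|\leq D^2A\varphi m|\cK|.
$$
So every non-empty $\cK\subset\cS$ has a member $K$ with $\sum_{K'\in\cK}b(K,K')\leq D^2A\varphi m$. Removing such members one after the other, we order $\cS$ in such a way that the upper triangular part $b_+$ of $b$ has row sums at most $D^2A\varphi m$. Its column sums are at most $D^2m$, since a small piece has at most $Dm$ neighbouring sites, each adjacent to at most $D$ pieces. The squared norm of a nonnegative matrix is at most its largest row sum times its largest column sum. As $b=b_++b_+^{T}$, we get (\ref{normb}).

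\vip

{\bf Step 2.} A {\it bridge} between two distinct small pieces $K$ and $K'$ is a self-avoiding path $(z_1,\dots,z_k)$ in $Z$, with $k\geq1$, such that $z_1$ is adjacent to $K$ and $z_k$ is adjacent to $K'$. Let $a(K,K')$ be the sum of $(2\delta)^k$ over all these bridges, and put $a(K,K)=0$.

The bridges with $k=1$ contribute $2\delta b$. The others contribute a symmetric nonnegative matrix with row sums at most
$$
\sum_{k\geq2}Dm\cdot D^{k-1}\cdot D\cdot(2\delta)^k\leq8D^3\delta^2m.
$$
By (\ref{normb}) and (\ref{small}), we deduce that $\|a\|\leq1/e$.

\vip

{\bf Step 3.} Consider the following three events.

(i) Some large piece receives no match during $(s,t]$. This has probability at most $|B|e^{-\la\delta m}=|B|e^{-\tau}$.

(ii) There is in $B$ a self-avoiding path of $m$ sown sites. This has probability at most $|B|(2D\delta)^m\leq|B|e^{-\tau}$.

(iii) There are distinct small pieces $K_0,\dots,K_r$, and pairwise disjoint bridges between $K_{i-1}$ and $K_i$ for $i=1,\dots,r$, all of whose sites are sown. Since the bridges are disjoint, this has probability at most
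$$
\sum_{K_0,\dots,K_r\in\cS}\;\prod_{i=1}^ra(K_{i-1},K_i)=\langle\indiq,a^r\indiq\rangle\leq|\cS|\,\|a\|^r\leq|B|e^{-\tau}.
$$

Let $E_{4d}(B)$ be the event that $\eta_s$ is sparse in $B$ and one of (i), (ii), (iii) occurs. Conditionally on $\cF_s$, it has probability at most $3|B|e^{-\tau}\leq p$, and it depends only on the marks in $B\times(s,t+\delta]$. So $E_{4d}$ is a rare family.

\vip

{\bf Step 4.} Assume that none of (i), (ii), (iii) occurs. A piece stays occupied until it burns all at once, and this happens at the latest when it receives a match. So every large piece burns during $(s,t]$. Consequently, each site of $\eta_t^+\cap B$ either lies in a small piece or is a sown site of $Z$.

Take two sites in the same piece of $\eta_t^+$ in $B$. Contract each small piece to a single vertex, and join the two sites by a self-avoiding path made of small pieces and of sown sites of $Z$. Distinct small pieces are not adjacent, so consecutive small pieces along this path are separated by sown bridges, and these bridges are disjoint. Since (iii) fails, the path contains at most $r$ small pieces. The rest of it consists of at most $r+1$ runs of sown sites, each of length less than $m$ since (ii) fails. Our two sites thus belong to a connected set with less than $(2r+1)m=L$ sites, and their distance is less than $L$.
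\end{proof}

\section{Proof of Theorem \ref{main}}\label{concl}

We prove slightly more, since $\eta_t\subset\eta_t^+$.

\begin{prop}\label{plus}
The bounds (\ref{tails}) hold with $\eta_t^+$ in place of $\eta_t$.
\end{prop}

\begin{proof}{\bf .}
We keep the parameters (\ref{choice}). Since $m\leq C\la^{-(8d-1)}$ and $L\leq Cm^{8d/(8d-1)}$, we have $L\leq C\la^{-8d}$. It therefore suffices to prove that
\begin{equation}\label{goal}
P[\rad(\eta_t^+,x)\geq n]\leq4d\,e^{-n/(2L)},\qquad P[|\cC(\eta_t^+,x)|\geq n]\leq4d\,e^{-n/(2L)^d},
\end{equation}
for $n\geq4L$ and for $n>(4L)^d$ respectively. Smaller values of $n$ are handled by increasing the constant $C$ in (\ref{tails}). If $V\subset\tor_N$ with $N<L$, both probabilities vanish, so we assume that $N\geq L$.

\vip

{\bf Step 1.} Cut $\zz/N\zz$ into arcs with lengths in $[L,2L)$, and call {\it blocks} the products of $d$ arcs. Two blocks are adjacent if they contain adjacent sites of $\tor_N$. This defines a graph with degrees at most $D$.

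For a block $Q$, let $B(Q)$ be the set of sites of $V$ at distance at most $L$ from $Q$. It has a diameter less than $4L$ and at most $(4L)^d$ sites, so that $B(Q)\in\cB$ by (\ref{small}). Say that $Q$ is {\it crossed} if some piece of $\eta_t^+$ in $B(Q)$ has a diameter at least $L$. We apply Propositions \ref{sparse} and \ref{local} with $s=t-\delta\geq1/2$: if $Q$ is crossed, then $E_i(B(Q))$ occurs for some $i\in\{1,\dots,4d\}$.

\vip

{\bf Step 2.} Consider $k$ given blocks. If two blocks are separated by at least three arcs, in both directions around the circle, in some coordinate, then their distance exceeds $2L+4$, and the corresponding sets $\widehat{B(Q)}$ are disjoint. So we can select at least $k/7^d$ of our blocks for which these sets are pairwise disjoint.

If all the blocks are crossed, then at least $k/(4d\,7^d)$ of the selected ones share the same index $i$. We sum over $i$ and over the possible subsets, and use that each family $E_i$ is rare. The probability that all $k$ blocks are crossed is thus at most $4d\,2^kp^{k/(4d\,7^d)}$.

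There are at most $D^{2k}$ connected sets of $k$ blocks containing the block of $x$, as one sees by walking around a spanning tree. Since $p\to0$ as $m\to\infty$, we can choose $m_0$ so large that for all $k\geq1$, the probability that one of these sets consists of crossed blocks is at most
\begin{equation}\label{animal}
4d\,(2D^2)^k\,p^{k/(4d\,7^d)}\leq4d\,e^{-k}.
\end{equation}

{\bf Step 3.} Assume that $\rad(\eta_t^+,x)\geq n\geq4L$, or that $|\cC(\eta_t^+,x)|\geq n>(4L)^d$. Then $\cC(\eta_t^+,x)$ is contained in no set $B(Q)$. If it meets a block $Q$, it thus contains a path inside $B(Q)$ from $Q$ to a site at distance $L$ from $Q$, and $Q$ is crossed.

The blocks met by the cluster form a connected set containing the block of $x$. There are at least $n/(2L)$ of them in the first case, and at least $n/(2L)^d$ in the second. Hence (\ref{goal}) follows from (\ref{animal}).
\end{proof}

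\section{The invariant distributions}\label{equil}

All the preceding estimates are uniform in the initial condition, so they apply to the stationary process on $\tor_N$. For a translation invariant law, we write
$$
\e=P[0\notin\eta],\qquad\theta(n)=P[|\cC|\geq n].
$$
These are probabilities of events depending on finitely many sites, so they pass to weak limits. When $0\notin\eta$, let $Y_1\geq Y_2\geq\dots\geq Y_D$ be the sizes of the distinct clusters adjacent to $0$, completed with zeros. We first deduce from Proposition \ref{sparse} a two-arm estimate at equilibrium. Here $m$ is again a free parameter, and we write $\varphi(m)$ and $p(m)$ for the quantities of Notation \ref{par}.

\begin{lem}\label{twoarm}
For all $\la\in(0,\la_0]$, $m\geq m_0$ and $N>4dm$, under $\Pi_{\la,N}$,
\begin{equation}
P[0\notin\eta,\;Y_2\geq m]\leq2A\varphi(m)\theta(m)+8d\,p(m).
\end{equation}
\end{lem}

\begin{proof}{\bf .}
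We may assume that $m_0\geq4d$, so that a cube $B$ with side $4dm$ belongs to $\cB$. Let $B'$ be the set of sites whose ball of radius $m$ is contained in $B$. Then $|B'|\geq(1-1/(2d))^d|B|\geq|B|/2$. Let $\cK$ be the family of all the pieces in $B$ with at least $m$ sites.

Suppose that $z\in B'$ is adjacent to two distinct clusters of size at least $m$. Each of them contains a connected set of $m$ sites which is adjacent to $z$, and hence included in $B$. So $z\in\Gamma(\cK)$. Moreover, $\sum_{K\in\cK}\max(|K|,m)$ is at most the number of sites of $B$ whose cluster has size at least $m$. Proposition \ref{sparse} with $s=1$ gives
$$
\frac{|B|}2P[0\notin\eta,\;Y_2\geq m]\leq E[|\Gamma(\cK)|]\leq A\varphi(m)|B|\theta(m)+(4d-1)p(m)|B|,
$$
as desired.
\end{proof}

\begin{proof} {\bf of Theorem \ref{equi}.}
{\bf Step 1.} We check point (a). Let $\delta$ be as in (\ref{choice}), and note that it does not depend on $N$. For an initial configuration $\eta_0$, let $\eta_0^+$ be the union of $\eta_0$ and of the sites sown during $(0,\delta]$. By stationarity and Proposition \ref{plus}, $\eta_0^+$ satisfies (\ref{tails}) when $\eta_0$ has law $\Pi_{\la,N}$. The events involved are local, so the same is true on $\zz^d$ when $\eta_0$ has law $\Pi$. In particular, (\ref{tails}) holds under $\Pi$, and the clusters of $\eta_0^+$ are a.s.\ finite.

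The sites outside $\eta_0^+$ stay vacant during $[0,\delta]$. So the dynamics on $[0,\delta]$ is uniquely defined, cluster of $\eta_0^+$ by cluster of $\eta_0^+$.

Let $f$ depend on a finite set $\Lambda$ of sites, and let $u\leq\delta$. On the event that $\rad(\eta_0^+,x)<n$ for all $x\in\Lambda$, $f(\eta_u)$ is a function of $\eta_0$ and of the marks within distance $n$ of $\Lambda$. This event and this function are the same on $\zz^d$ and on large tori, and the probability of the event tends to $1$ as $n\to\infty$, uniformly in $N$. Letting $N\to\infty$ along the subsequence defining $\Pi$, and then $n\to\infty$, we get $E_\Pi[f(\eta_u)]=E_\Pi[f(\eta_0)]$. In particular $\eta_\delta$ has law $\Pi$, and the construction can be repeated on $[\delta,2\delta]$, $[2\delta,3\delta]$, and so on.

\vip

{\bf Step 2.} We write two balance relations under $\Pi_{\la,N}$. Let $g$ be a function on the nonnegative integers with $g(0)=0$. The sum of $g(|K|)$ over all clusters $K$ has a constant expectation. A cluster $K$ burns at rate $\la|K|$, and a vacant site is filled at rate $1$. By translation invariance,
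$$
\la E[g(|\cC|)]=E\Big[\indiq_{\{0\notin\eta\}}\Big(g\Big(1+\sum_iY_i\Big)-\sum_ig(Y_i)\Big)\Big].
$$
The choice $g(y)=y$ gives the identity of Drossel and Schwabl \cite{ds},
\begin{equation}\label{mean}
\la E[|\cC|]=\e.
\end{equation}
Next take $g(y)=(y-Dk)_+$, where $k\geq1$. The left-hand side is at least $\e-\la Dk$ by (\ref{mean}). The increment on the right-hand side vanishes unless $Y_1\geq k$, and it is at most $1+\sum_{i\geq2}\min(Y_i,Dk)$. Hence
\begin{equation}\label{flux}
\e-\la Dk\leq E\big[\indiq_{\{0\notin\eta,\;Y_1\geq k\}}\big(1+D\min(Y_2,Dk)\big)\big].
\end{equation}
Since $P[0\notin\eta,\;Y_1\geq k]\leq D\theta(k)$, we find in particular
\begin{equation}\label{crude}
\e-\la Dk\leq2D^3k\,\theta(k).
\end{equation}

{\bf Step 3.} Let $k\leq N$, and let $K$ be a cluster with $|K|<k$. The Loomis--Whitney inequality \cite{lw} states that $|K|^{d-1}$ is at most the product of the cardinalities of the $d$ coordinate projections of $K$. So in some direction, at least $|K|^{1-1/d}$ coordinate lines meet $K$. None of them is contained in $K$, so each contains a site of $\partial K$. Thus $|K|\leq k^{1/d}|\partial K|$. We sum over these clusters, noting that a vacant site is adjacent to at most $D$ of them. This gives $1-\e-\theta(k)\leq Dk^{1/d}\e$, whence
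\begin{equation}\label{iso}
\theta(k)\geq1-(D+1)k^{1/d}\e.
\end{equation}
Relations (\ref{crude}) and (\ref{iso}) pass to the limit $\Pi$, for every $k\geq1$. So does (\ref{mean}), because $|\cC|$ is uniformly integrable by Theorem \ref{main}.

\vip

{\bf Step 4.} We prove (b) and (c). Put $\chi=E_\Pi[|\cC|]$. By (\ref{mean}), $0<\chi\leq1/\la$. For $k=\lceil4\chi\rceil$, Markov's inequality gives $\theta(k)\leq1/4$. Then (\ref{iso}) and (\ref{mean}) imply that
$$
\la\chi(4\chi+1)^{1/d}\geq\frac1{2(D+1)}.
$$
If $\chi\geq1$, we get $\chi\geq c\la^{-d/(d+1)}$. If $\chi<1$, we get $\chi\geq c/\la$, which is enough since $\la\leq\la_0$. This proves (b).

Now let $1\leq k\leq(4D(D+1)\la)^{-d/(d+1)}$, and assume that $\theta(k)<1/2$, since otherwise (c) is clear. By (\ref{iso}), $\e\geq k^{-1/d}/(2(D+1))\geq2\la Dk$. So (\ref{crude}) yields
$$
\theta(k)\geq\frac\e{4D^3k}\geq\frac{k^{-1-1/d}}{8D^3(D+1)},
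$$
which proves (c).

\vip

{\bf Step 5.} It remains to prove (d). Let $\ell\geq m_0$ be a power of $2$. In the sums below, $m$ runs over powers of $2$. We have
$$
\min(Y_2,Dk)\leq\ell+\sum_{\ell\leq m\leq Dk}m\,\indiq_{\{Y_2\geq m\}}.
$$
Inserting this in (\ref{flux}) and using Lemma \ref{twoarm}, we obtain under $\Pi_{\la,N}$, for $N$ large,
\begin{equation}\label{last}
\e-\la Dk\leq D(1+D\ell)\theta(k)+D\sum_{\ell\leq m\leq Dk}m\big(2A\varphi(m)\theta(m)+8d\,p(m)\big).
\end{equation}
This inequality involves finitely many local probabilities, and $A$ and $m_0$ do not depend on $\la$. It therefore holds under every element of $\cI_\la$, and then under $\Pi_0$ with $\la=0$.

Suppose that $E_{\Pi_0}[|\cC|^\alpha]<\infty$ for some $\alpha>1-1/(4d-1)$. Then $\theta(m)=O(m^{-\alpha})$. Recall that $\varphi(m)$ equals $m^{-1/(4d-1)}$ times a power of $\log m$, and that $p(m)=e^{-(\log m)^2/2}$. So the series in (\ref{last}), extended to all powers of $2$ from $\ell$ on, converges. Letting $k\to\infty$ and then $\ell\to\infty$, we find that $\e=0$. By translation invariance, all the sites are then occupied $\Pi_0$-a.s. Hence $|\cC|=\infty$, which is a contradiction.
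\end{proof}

\end{document}
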